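\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Cluster repulsion on quasi-transitive graphs]{Cluster repulsion in Bernoulli percolation on all quasi-transitive graphs}
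\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in Bernoulli$(p)$ bond percolation on any quasi-transitive graph, and for any $p$, almost surely no two distinct clusters come within bounded distance of each other infinitely often.
This answers a 1999 question of H\"aggstr\"om, Peres, and Schonmann.
Tim\'ar had answered it for unimodular graphs, and in general Bell, Chu, Rodgers, Terlov, and Tserunyan had shown that the set where two clusters touch has finite modular weight.

The proof treats unimodular and nonunimodular graphs alike.
Its main new tool is a relative entropy inequality, valid on every graph, which shows that conditioning two clusters to approach each other has little effect on the other clusters nearby, however unlikely the approach may be.
We also give a Cayley graph on which the set where two infinite clusters touch has infinite expected size.
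\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Percolation on general quasi-transitive graphs, whose systematic study began with Benjamini and Schramm \cite{BS96}, can have a phase that is absent on Euclidean lattices: infinitely many infinite clusters may coexist.
Much of what is known about this phase rests on the mass transport principle, and hence on unimodularity.
On a nonunimodular graph the principle holds only after a tilt, so that it controls the weights of sets rather than their cardinalities.
Yet these graphs always have a nonuniqueness phase, by a theorem of Hutchcroft \cite{Hut20}.
In this paper we show that on every quasi-transitive graph, distinct clusters stay away from each other outside a finite set.

We first fix some terminology.
Unless stated otherwise, a \textit{graph} $G=(V,E)$ is simple, connected, and locally finite.
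It is \textbf{quasi-transitive} if $\Aut(G)$ has finitely many orbits on $V$.
In \textbf{Bernoulli$(p)$ percolation}, with law $\pr_p$, each edge is \textbf{open} with probability $p$ and \textbf{closed} otherwise, independently of the others.
The set $\omega$ of open edges is the \textbf{configuration}, and the components of $(V,\omega)$ are its \textbf{clusters}.
We write $C_x$ for the cluster of $x$, and $x\conn y$ if $C_x=C_y$; for sets, $S\conn S'$ means that some cluster meets both.
The \textbf{touching set} $\tau(C,C')$ of two distinct clusters consists of the vertices of $C$ that have a neighbor in $C'$, and we put $\tau(C,C)=\emptyset$.

Following H\"aggstr\"om, Peres, and Schonmann \cite{HPS99}, we say that $G$ exhibits \textbf{cluster repulsion} at $p$ if all touching sets are finite $\pr_p$-almost surely.
This can fail without quasi-transitivity, and they posed the following problem; see also the survey \cite{HJ06}.

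\begin{ques}[{\cite[p.~87]{HPS99}}]\label{ques:HPS}
Is there cluster repulsion at every $p\in[0,1]$ on every quasi-transitive graph?
\end{ques}

They observed that an infinite touching set forces a jump at $p$ in some \textbf{two-point function} $\varphi_{u,v}(q):=\pr_q(u\conn v)$, so that there are at most countably many exceptional parameters.
Such jumps do occur on transitive graphs \cite[Section 5.1]{HH21}, and so the question cannot be settled by proving continuity.

In 2006, Tim\'ar \cite{Tim06} gave a positive answer when $\Aut(G)$ is unimodular.
For general graphs, the best previous result is due to Bell, Chu, Rodgers, Terlov, and Tserunyan \cite{BCRTT25}.
Give each vertex the Haar measure of its stabilizer as a weight, and call a set \textbf{light} if its total weight is finite.
Their heavy cluster repulsion theorem states that touching sets are almost surely light.
In a unimodular graph the light sets are the finite ones.
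In a nonunimodular graph they can be infinite, and there is a range of $p$ in which the infinite clusters are themselves light.
We answer Question~\ref{ques:HPS} in full.

\begin{thm}\label{thm:main}
Every quasi-transitive graph exhibits cluster repulsion at every $p\in[0,1]$.
Moreover, $\pr_p$-almost surely, for any two distinct clusters $C,C'$ and any $r\ge1$, only finitely many vertices of $C$ lie within distance $r$ of $C'$.
\end{thm}

Our proof uses neither weights nor the earlier repulsion theorems.
Mass transport enters only through one cited result, namely that connectivity decays whenever there is more than one infinite cluster \cite{LS99,Tang19}.

The main new ingredient is an inequality that requires no symmetry and may be of independent interest.
For vertices $u,v$ and a finite set $W\subseteq V$, let
\begin{equation}\label{eq:N}
\cN(W):=\{u\nconn v,\ u\conn W,\ v\conn W\}
\end{equation}
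be the event that the clusters of $u$ and $v$ are distinct and both reach $W$.
This event is not monotone, and it may have a tiny probability.
The inequality says that if, given $\cN(W)$, a set $S$ is unlikely to meet these two clusters, then the clusters of $S$ have nearly their unconditioned law.

\begin{thm}\label{thm:entropy}
Let $G$ be any graph, let $p\in(0,1)$ and $u,v\in V$, and let $S,W\subseteq V$ be finite.
Put $\cN:=\cN(W)$ and $\cN_S:=\cN\cap\{u\nconn S,\ v\nconn S\}$, and suppose that $\pr_p(\cN_S)>0$.
Then every event $\cA$ that is determined by the clusters $(C_s)_{s\in S}$ satisfies
\[
\big|\pr_p(\cA\mid\cN_S)-\pr_p(\cA)\big|^2\le\frac{1}{p(1-p)}\log\frac{\pr_p(\cN)}{\pr_p(\cN_S)}.
\]
\end{thm}

Finally, we show that finiteness in Theorem~\ref{thm:main} cannot be improved to integrability.
In particular, the theorem cannot be proved by bounding the first moment at $p$.

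\begin{prop}\label{prop:example}
There are a Cayley graph, adjacent vertices $u,v$, a parameter $p\in(0,1)$, and $c>0$ such that, for all $n\ge1$,
\[
\pr_p\big(C_u\text{ and }C_v\text{ are infinite and }|\tau(C_v,C_u)|\ge n\big)\ge c\,n^{-1/2}.
\]
\end{prop}

\begin{remark}
Our proof gives no rate, and we do not know whether $n^{-1/2}$ is the heaviest possible tail.
Also, like Question~\ref{ques:HPS}, our results concern Bernoulli bond percolation.
Tim\'ar's unimodular argument extends to site percolation and to insertion and deletion tolerant processes, and we make no such claim here.
\end{remark}

\subsection{Outline of the argument and our main contributions}

The proofs in \cite{Tim06,BCRTT25} view a touching set from a typical one of its points.
They show that an infinite (respectively, non-light) touching set must branch, and then rule out branching by mass transport or by hyperfiniteness.
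A light touching set has no typical point in this sense, since most of its weight is carried by finitely many vertices.
Seen from its other vertices, the configuration is conditioned on events of vanishing probability.
We control this conditioning directly.

Suppose that adjacent vertices $u,v$ have infinitely touching clusters with positive $\pr_p$-probability, and put $\chi(q):=\E_q|\tau(C_v,C_u)|$.
We reach a contradiction in four steps.

\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{step:finite} There are parameters $q<p$, arbitrarily close to $p$, with $\chi(q)<\infty$.
At these parameters $\tau(C_v,C_u)$ is still very large with probability bounded below.

\item\label{step:room} Given that $C_u$ and $C_v$ approach each other at some location, with probability bounded below there is a second pair of clusters nearby that has a very large touching set (Proposition~\ref{prop:room}).
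The bound is uniform in the location.

\item\label{step:glue} A local modification attaches the second pair to the first.
This creates a bridge of $C_v$, close to $C_u$, beyond which lie very many vertices adjacent to $C_u$.
Summing over locations, the expected number of such bridges is at least a constant times $\chi(q)$.

\item\label{step:bridges} On any graph of bounded degree, the expected number of such bridges is an arbitrarily small fraction of $\chi(q)$ (Proposition~\ref{prop:bridges}).
\end{enumerate}

Step~\ref{step:finite} is a quantitative form of the observation in \cite{HPS99}, and the idea of approaching $p$ from below through nonexceptional parameters is taken from the first proof in \cite{BCRTT25}.
The reduction to $2$-connected graphs and the gluing of two pairs by Menger's theorem in step~\ref{step:glue} are Tim\'ar's \cite[Lemmas 2.1--2.3]{Tim06}.

Our main contributions are step~\ref{step:room} and its combination with step~\ref{step:bridges}.
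Step~\ref{step:room} rests on Theorem~\ref{thm:entropy}, and on a use of the BK inequality in the spirit of the tree-graph inequalities \cite{AN84,Hut21}.
Relative entropy along an exploration was used by Dewan and Muirhead \cite{DM23} and by Hutchcroft \cite{Hut22} to compare different parameters.
Here we use it to pass from conditioning on one cluster, where there is monotonicity, to conditioning on two.
Step~\ref{step:bridges} adapts the classical fact that a branching process either dies out or grows without bound.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Insertion tolerance and explorations}\label{sec:explore}

An edge is \textbf{incident} to a set of vertices if it has an endpoint in that set.
We use the Harris and BK inequalities \cite[Chapter 2]{Gri99}, the latter only for events witnessed by finite open paths.
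In the \textbf{monotone coupling}, the edges carry independent uniform labels in $[0,1]$, and $\omega_q$ consists of those with label at most $q$.

Insertion and deletion tolerance will be used in the following form.
Fix a set of $k$ edges, and suppose that every configuration in an event $\cA$ can be changed on these edges into a configuration in an event $\cA'$.
Conditioning on the remaining edges gives
\begin{equation}\label{eq:energy}
\pr_q(\cA')\ge\min(q,1-q)^k\,\pr_q(\cA).
\end{equation}

For $U\subseteq V$, let $\pr_q^U$ denote Bernoulli$(q)$ percolation with all edges incident to $U$ declared closed.
Condition on the vertex sets of the clusters of one or two given vertices, and let $U$ be their union, which may be infinite.
Then the edges not contained in $U$ are distributed as under $\pr_q^U$.
We refer to this standard fact as the \textbf{Markov property}.

Fix an enumeration of $E$.
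The \textbf{exploration} from a finite set $S$ reveals edges one at a time.
At step $t$ it picks the first unrevealed edge $e_t=\{a_t,b_t\}$ that has an endpoint $a_t$ joined to $S$ by a possibly trivial path of revealed open edges.
(If both endpoints qualify, they are named by a fixed rule.)
It sets $X_t:=1$ if $e_t$ is open and $X_t:=0$ otherwise.
If no such edge exists, the exploration stops and all later $X_t$ are $0$.
Put $\cF_t:=\sigma(X_1,\dots,X_t)$, so that $b_t$ is $\cF_{t-1}$-measurable.
Every edge incident to the clusters of $S$ is eventually revealed, and hence $(X_t)_{t\ge1}$ determines these clusters.

\subsection{Touching sets and the two-point function}

\begin{lem}\label{lem:ae}
On any graph, and for any vertices $u,v$, the quantity $\chi(q)=\E_q|\tau(C_v,C_u)|$ is finite for Lebesgue-almost every $q\in(0,1)$.
\end{lem}

\begin{proof}
Let $q'=q+\eps(1-q)$.
Given $\omega_q$, each closed edge is open in $\omega_{q'}$ independently with probability $\eps$.
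At least $|\tau(C_v,C_u)|$ closed edges join $C_v$ to $C_u$, so
\[
\varphi_{u,v}(q')-\varphi_{u,v}(q)\ge\E_q\big[1-(1-\eps)^{|\tau(C_v,C_u)|}\big].
\]
Divide by $\eps$ and let $\eps\downarrow0$.
By Fatou's lemma, $\chi(q)\le(1-q)\varphi_{u,v}'(q)$ wherever the monotone function $\varphi_{u,v}$ is differentiable.
\end{proof}

The following theorem is due to Lyons and Schramm \cite[Theorem 4.1]{LS99} in the unimodular transitive case and to Tang in general.

\begin{thm}[{\cite[Theorem 1.3]{Tang19}}]\label{thm:decay}
Let $G$ be an infinite quasi-transitive graph.
If there is more than one infinite cluster $\pr_p$-almost surely, then $\inf_{x,y\in V}\varphi_{x,y}(p)=0$.
\end{thm}

We use it through the next lemma.

\begin{lem}\label{lem:far}
Let $G$ be quasi-transitive, let $p\in(0,1)$, and suppose that $\inf_{x,y}\varphi_{x,y}(p)=0$.
For every finite $S\subseteq V$ and every $N\ge1$ there are $\gamma_1,\dots,\gamma_N\in\Aut(G)$ with
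\[
\sum_{i<j}\pr_p(\gamma_iS\conn\gamma_jS)\le\frac1N.
\]
\end{lem}

\begin{proof}
By the Harris inequality, $\rho(x,y):=-\log\varphi_{x,y}(p)$ is an $\Aut(G)$-invariant metric, and by assumption it is unbounded.
Fix $o\in V$.
Every vertex is within bounded graph distance, and hence within bounded $\rho$-distance, of the orbit of $o$, so this orbit is $\rho$-unbounded.
We can therefore choose $\gamma_1,\dots,\gamma_N$ one after another so that all $\rho(\gamma_io,\gamma_jo)$ with $i\ne j$ are as large as we like.
It remains to note that
\[
\pr_p(\gamma_iS\conn\gamma_jS)\le|S|^2\exp\Big(2\max_{s\in S}\rho(o,s)-\rho(\gamma_io,\gamma_jo)\Big).\qedhere
\]
\end{proof}

\subsection{Blocks and disjoint paths}\label{sec:blocks}

A graph is \textbf{$2$-connected} if it has at least three vertices and stays connected after any one vertex is removed.
The edge set of a graph is partitioned into \textbf{blocks}, where two distinct edges are in the same block exactly when they lie on a common cycle.
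We regard blocks as subgraphs; those with more than one edge are $2$-connected.
We need three elementary facts, which also appear in \cite[Section 2]{Tim06}.

\begin{enumerate}[label=(B\arabic*),leftmargin=*]
\item\label{B:qt} A block $H$ of a quasi-transitive graph is quasi-transitive.
Indeed, there are finitely many orbits of edges, and an automorphism that maps some edge of $H$ into $H$ preserves $H$.

\item\label{B:finite} In a $2$-connected graph, any finite set of vertices is contained in a finite $2$-connected subgraph.
Indeed, fix an edge $e$ and take the union of cycles through $e$, one containing each of the given vertices.

\item\label{B:Menger} In a finite $2$-connected graph, any two sets of two vertices are joined by two vertex-disjoint, possibly trivial, paths.
This is Menger's theorem.
\end{enumerate}

\subsection{Relative entropy}

For probability measures $\mu\ll\nu$ on a finite set, let $D(\mu\|\nu):=\sum_x\mu(x)\log(\mu(x)/\nu(x))$.
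We write $D(a\|b)$ for the relative entropy of Bernoulli$(a)$ with respect to Bernoulli$(b)$.
The following facts are standard \cite{CT06}.
If $\mu\le c\nu$, then $D(\mu\|\nu)\le\log c$.
Pinsker's inequality states that $2|\mu(\cA)-\nu(\cA)|^2\le D(\mu\|\nu)$ for all $\cA$.
Together with $\log x\le x-1$, it gives
\begin{equation}\label{eq:bernoulli}
2(a-b)^2\le D(a\|b)\le\frac{(a-b)^2}{b(1-b)}\qquad\text{for }a\in[0,1],\ b\in(0,1).
\end{equation}
Finally, if $\mu^{(n)}$ and $\nu^{(n)}$ are the laws of a binary sequence $(X_1,\dots,X_n)$ under $\mu$ and $\nu$, then the \textbf{chain rule} states that
\begin{equation}\label{eq:chain}
D\big(\mu^{(n)}\big\|\nu^{(n)}\big)=\sum_{t=1}^n\E_\mu\Big[D\big(\mu(X_t=1\mid\cF_{t-1})\,\big\|\,\nu(X_t=1\mid\cF_{t-1})\big)\Big].
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Typical clusters near a touching point}\label{sec:room}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

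From now on, $K$ and $L$ denote the vertex sets of $C_u$ and $C_v$.

\subsection{Proof of Theorem~\ref{thm:entropy}}

Conditioning on $\cN_S$ biases the exploration from $S$, because the edges leading into $K$ or $L$ must be closed.
We bound the bias due to $K$ after freezing $L$, and vice versa.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Put $\mu:=\pr_p(\,\cdot\mid\cN_S)$ and $\kappa:=\log(\pr_p(\cN)/\pr_p(\cN_S))$.
Run the exploration from $S$ and define
\[
\alpha_t:=\mu(b_t\in K\mid\cF_{t-1}),\qquad
\beta_t:=\mu(b_t\in L\mid\cF_{t-1}),\qquad
\widetilde\alpha_t:=\mu(b_t\in K\mid L,\cF_{t-1}).
\]
After the exploration has stopped we set these to $0$; such steps contribute nothing to any of the entropies below.
The event $\cN_S$ is determined by $(K,L)$, and on it $S$ is disjoint from $K\cup L$.
So the Markov property gives, as long as the exploration runs,
\begin{equation}\label{eq:bias}
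\mu(X_t=1\mid K,L,\cF_{t-1})=p\,\ind\{b_t\notin K\cup L\}.
\end{equation}

\medskip
\noindent\textbf{Step 1: a density bound given $L$.}
Let $\cL$ be the event that $L$ meets $W$ and is disjoint from $S\cup\{u\}$.
On $\cL$, put
\[
g(L):=\pr_p^L(u\conn W),\qquad h(L):=\pr_p^L(u\conn W,\ u\nconn S).
\]
By the Markov property, $\E_p[h(L)\ind_\cL]=\pr_p(\cN_S)$ and $\E_p[g(L)\ind_\cL]\le\pr_p(\cN)$.
The law of $L$ under $\mu$ has density $h(L)\ind_\cL/\pr_p(\cN_S)$ with respect to its law under $\pr_p$.
Hence, by Jensen's inequality,
\begin{equation}\label{eq:jensen}
\E_\mu\log\frac{g(L)}{h(L)}\le\log\E_\mu\frac{g(L)}{h(L)}\le\kappa.
\end{equation}

Under $\mu(\,\cdot\mid L)$, the edges not contained in $L$ have law $\pr_p^L(\,\cdot\mid u\conn W,\ u\nconn S)$.
If $u\nconn S$, then an open path starting at $u$ uses no revealed edge, since every revealed open edge is connected to $S$.
Given $\cF_n$, the unrevealed edges keep their law under $\pr_p^L$, and closing the revealed ones can only make $u\conn W$ less likely.
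Therefore
\[
\pr_p^L(u\conn W,\ u\nconn S\mid\cF_n)\le g(L).
\]
By Bayes' formula, the law of $(X_1,\dots,X_n)$ under $\mu(\,\cdot\mid L)$ has density at most $g(L)/h(L)$ with respect to its law under $\pr_p^L$.
The corresponding relative entropy is thus at most $\log(g(L)/h(L))$.

\medskip
\noindent\textbf{Step 2: the bias due to one cluster.}
We compute the same relative entropy by the chain rule.
If $b_t\in L$, then $X_t=0$ under both measures, and $\widetilde\alpha_t=0$.
If $b_t\notin L$, then the conditional probability that $X_t=1$ is $p$ under $\pr_p^L$, and by \eqref{eq:bias} it is $p(1-\widetilde\alpha_t)$ under $\mu(\,\cdot\mid L)$.
By \eqref{eq:bernoulli}, in either case step $t$ contributes at least $2p^2\widetilde\alpha_t^{\,2}$.
Averaging over $L$ and using \eqref{eq:jensen}, we get $2p^2\sum_{t\le n}\E_\mu\widetilde\alpha_t^{\,2}\le\kappa$.
Since $\alpha_t=\E_\mu[\widetilde\alpha_t\mid\cF_{t-1}]$, Jensen's inequality gives the first of the bounds
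\begin{equation}\label{eq:squares}
\sum_{t\ge1}\E_\mu\alpha_t^2\le\frac{\kappa}{2p^2},\qquad\sum_{t\ge1}\E_\mu\beta_t^2\le\frac{\kappa}{2p^2}.
\end{equation}
The second follows by exchanging $u$ and $v$.

\medskip
\noindent\textbf{Step 3: the total bias.}
By \eqref{eq:bias}, $\mu(X_t=1\mid\cF_{t-1})=p(1-\alpha_t-\beta_t)$ while the exploration runs.
Under $\pr_p$ this probability is $p$.
So \eqref{eq:chain}, \eqref{eq:bernoulli}, and \eqref{eq:squares} give, for every $n$,
\[
D\big(\mu^{(n)}\big\|\pr_p^{(n)}\big)\le\frac{p}{1-p}\sum_{t\le n}\E_\mu(\alpha_t+\beta_t)^2\le\frac{2\kappa}{p(1-p)}.
\]
By Pinsker's inequality, the conclusion of the theorem holds for all $\cA\in\bigcup_n\cF_n$.
By approximation it holds on $\sigma(X_1,X_2,\dots)$, which contains all events determined by the clusters of $S$.
\end{proof}

\subsection{Finding a second pair of clusters}

To apply Theorem~\ref{thm:entropy} we need a set $S$ that is unlikely to meet $K\cup L$.
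We take $W$ to be a union of many mutually remote candidates for $S$.

\begin{lem}\label{lem:avoid}
Let $G$ be any graph, let $q\in(0,1)$, and let $S_1,\dots,S_N$ be finite sets of vertices with $\sum_{i<j}\pr_q(S_i\conn S_j)\le1/N$.
Put $W:=\bigcup_iS_i$, and suppose that $\cN:=\cN(W)$ has positive probability.
Then for some $i$,
\[
\pr_q(\cN_{S_i})\ge(1-6/N)\,\pr_q(\cN).
\]
\end{lem}

\begin{proof}
Suppose that $K$ meets three of the sets, and choose a vertex of $K$ in each.
These three vertices and $u$ lie in a finite open tree.
Four vertices of a tree, not necessarily distinct, can be split into two pairs that are joined by edge-disjoint paths: take a pairing of least total length.
Hence $\{u\conn W\}$ and $\{S_i\conn S_j\}$ occur disjointly for some $i<j$.
For any fixed set $L$ not containing $u$, the BK inequality and $\pr_q^L(S_i\conn S_j)\le\pr_q(S_i\conn S_j)$ now give
\[
\pr_q^L(K\text{ meets at least three of the }S_i)\le\frac1N\,\pr_q^L(u\conn W).
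\]
Integrate over the law of $L$ on the event $\{u\notin L,\ L\cap W\ne\emptyset\}$.
We find that, given $\cN$, the set $K$ meets at least three of the $S_i$ with probability at most $1/N$.
The same holds for $L$.
So, given $\cN$, the expected number of $i$ for which $S_i$ meets $K\cup L$ is at most $4+N\cdot2/N=6$.
Some $i$ therefore has conditional probability at most $6/N$.
\end{proof}

For $M\ge1$, put
\[
\psi_M(q):=\pr_q\big(|\tau(C_v,C_u)|\ge M\big).
\]
Let $\cD_M(W)$ be the event that $\cN(W)$ occurs and that $W$ meets two further clusters $C,C'$, distinct from each other and from $C_u$ and $C_v$, with $|\tau(C,C')|\ge M$.

\begin{prop}\label{prop:room}
Let $G$ be quasi-transitive, let $p\in(0,1)$ satisfy $\inf_{x,y}\varphi_{x,y}(p)=0$, let $u\ne v$, and let $\eta\in(0,1)$.
There is a finite set $W$, with $|W|\ge2$, such that for all $q\in[p/2,p]$, all $M\ge1$, and all $\gamma\in\Aut(G)$,
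\[
\pr_q\big(\cD_M(\gamma W)\big)\ge\tfrac12\big(\psi_M(q)-\eta\big)\,\pr_q\big(\cN(\gamma W)\big).
\]
\end{prop}

We stress that $u$ and $v$ stay fixed while $W$ is translated, and that $W$ depends on neither $q$ nor $M$.

\begin{proof}
Fix an integer $N\ge24/(\eta^2p(1-p))$; in particular $N\ge12$.
Let $\gamma_1,\dots,\gamma_N$ be given by Lemma~\ref{lem:far} for the set $\{u,v\}$, and put $W:=\bigcup_i\gamma_i\{u,v\}$.

Fix $q$, $M$, and $\gamma$.
We may assume that $\cN:=\cN(\gamma W)$ has positive probability and that $\psi_M(q)>\eta$.
By invariance and monotonicity, Lemma~\ref{lem:avoid} applies at $q$ to the sets $S_i:=\gamma\gamma_i\{u,v\}$.
It gives an index $i$ with
\[
\pr_q(\cN_{S_i})\ge\tfrac12\pr_q(\cN)\qquad\text{and}\qquad\log\frac{\pr_q(\cN)}{\pr_q(\cN_{S_i})}\le\frac{12}{N}.
\]
Let $\cA$ be the event $|\tau(C_{\gamma\gamma_iv},C_{\gamma\gamma_iu})|\ge M$.
It is determined by the clusters of $S_i$, and $\pr_q(\cA)=\psi_M(q)$.
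As $q(1-q)\ge p(1-p)/2$, Theorem~\ref{thm:entropy} gives $\pr_q(\cA\mid\cN_{S_i})\ge\psi_M(q)-\eta$.
Since $\cA\cap\cN_{S_i}\subseteq\cD_M(\gamma W)$, the result follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bridges with large branches are rare}\label{sec:bridges}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $H$ is a graph with all degrees at most $d$, not necessarily connected, and $A$ is an arbitrary set of vertices of $H$, which we call \textbf{marked}.
Later $H$ will be $G$ with $K$ removed, and the marked vertices will be those close to $K$.

\begin{defn}
A \textbf{bridge} of $C_v$ is an open edge whose deletion splits $C_v$ into two components.
The component not containing $v$ is the \textbf{branch} of the bridge, and the endpoint in the branch is its \textbf{head}.
A bridge is \textbf{$n$-large} if its head is marked and its branch contains at least $n$ marked vertices.
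Let $\Lambda_n$ be the number of $n$-large bridges of $C_v$.
\end{defn}

Distinct bridges have distinct heads, because a bridge with head $w$ is the last edge of every simple open path from $v$ to $w$.

\begin{prop}\label{prop:bridges}
For all $d\ge1$, $p\in(0,1)$, and $\eps>0$ there is an $n$ such that, for all $H$, $A$, $v$ as above and all $q\le p$,
\[
\E_q\Lambda_n\le\eps\,\E_q|C_v\cap A|.
\]
\end{prop}

Given a marked vertex $w$, we split the marked vertices of its cluster into \textbf{generations} $Z_1=\{w\},Z_2,\dots$.
Here $z\in Z_i$ if $i$ is the least number of marked vertices on an open path from $w$ to $z$, both ends included.
Fix integers $m,j\ge1$, and put $Y:=|Z_1|+\dots+|Z_{2j}|$.
We call the cluster \textbf{thin from $w$} if it has at least $mj$ marked vertices but $Y<mj$.

\begin{lem}\label{lem:thin}
For $q\le p$, the cluster of $w$ is thin from $w$ with $\pr_q$-probability at most $\delta:=\big(1-(1-p)^{dm}\big)^j$.
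\end{lem}

\begin{proof}
Reveal the cluster in rounds.
In round $i$, reveal the unrevealed edges incident to $Z_i$, and keep exploring from each newly reached unmarked vertex, but not from the newly reached marked vertices.
The latter form $Z_{i+1}$.
At the start of round $i$ the set $Z_i$ is known, and the unrevealed edges are still independent Bernoulli$(q)$ variables.
If $|Z_i|<m$, then with conditional probability at least $(1-p)^{dm}$ all unrevealed edges incident to $Z_i$ are closed, in which case all later generations are empty.

If the cluster is thin, then some generation after $Z_{2j}$ is nonempty, and at least $j$ of the first $2j$ generations have fewer than $m$ elements.
So the process has survived at least $j$ rounds of the kind just described, which has probability at most $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bridges}]
Choose $m$ with $2/m\le\eps/2$, then $j$ with $\delta\le\eps/2$, and put $n:=mj$.
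For each bridge $e$ with a marked head, let $Y_e$ be the quantity $Y$ computed inside the branch of $e$, starting from its head.
If $e$ is $n$-large, then either $Y_e\ge mj$ or its branch is thin from its head.
We bound the two kinds of bridges separately.

Fix $z\in C_v\cap A$, and consider the bridges with marked heads whose branches contain $z$.
They lie on every simple open path from $v$ to $z$, always in the same order, say $e_1,\dots,e_\ell$.
Every open path from the head of $e_i$ to $z$ visits the heads of $e_i,\dots,e_\ell$.
So the generation of $z$ in the branch of $e_i$ is at least $\ell-i+1$, and $z$ is counted in at most $2j$ of the $Y_e$.
Thus $\sum_eY_e\le2j|C_v\cap A|$, and at most $(2/m)|C_v\cap A|$ bridges have $Y_e\ge mj$.

Next, fix an edge $e=\{w',w\}$ with $w$ marked, and let $U$ be the vertex set of the cluster of $v$ in $\omega\setminus\{e\}$.
Then $e$ is a bridge with head $w$ exactly when $e$ is open, $w'\in U$, and $w\notin U$.
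On this event, given $U$, the branch of $e$ is the cluster of $w$ in Bernoulli$(q)$ percolation on $H\setminus U$.
By Lemma~\ref{lem:thin}, it is thin from $w$ with conditional probability at most $\delta$.
Sum over $(w',w)$ and recall that distinct bridges have distinct heads.
The expected number of bridges with a marked head and a thin branch is then at most $\delta\,\E_q|C_v\cap A|$.
Adding the two bounds finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finiteness of touching sets}\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section, $d$ is the maximum degree of $G$.

\subsection{Gluing two pairs of clusters}

The following deterministic lemma is a quantitative version of the construction in \cite[Lemma 2.3]{Tim06}.

\begin{lem}\label{lem:glue}
Let $B$ be a finite $2$-connected subgraph of $G$, and let $k$ be the number of edges of $G$ incident to $V(B)$.
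Let $\omega$ be a configuration in which $C_u$ and $C_v$ are distinct and both meet $B$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{glue:a} If $W\subseteq V(B)$ and $|W|\ge2$, then $\omega$ can be changed on these $k$ edges so that $\cN(W)$ occurs.

\item\label{glue:b} Suppose that $B$ meets two further clusters $C,C'$ with $|\tau(C,C')|\ge k+k^2dn$, where $n\ge1$.
Then $\omega$ can be changed on these $k$ edges so that the following holds.
The clusters of $u$ and $v$ are distinct, the cluster of $u$ meets $B$, and the cluster of $v$ has a bridge whose head is adjacent to $B$ and whose branch contains at least $n$ vertices adjacent to the cluster of $u$.
\end{enumerate}
\end{lem}

\begin{proof}
Call the components of the open graph on $V\setminus V(B)$ \textit{pieces}.
Follow an open path from $u$ until it first meets $B$, at a vertex $x_u$.
If $u\notin V(B)$, let $f_u$ be the last edge of this path; it joins the piece of $u$ to $x_u$.
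If $u\in V(B)$, then $x_u=u$ and no such edge is needed.
Define $x_v$ and $f_v$ in the same way, and note that $x_u\ne x_v$.

\ref{glue:a} By \ref{B:Menger}, there are two disjoint paths in $B$ from $\{x_u,x_v\}$ to two vertices of $W$.
Open these paths and the edges $f_u,f_v$, and close all other edges incident to $V(B)$.
The new cluster of $u$ consists of one of the paths and, if $u\notin V(B)$, the piece of $u$.
The same holds for $v$ with the other path.
So $\cN(W)$ occurs.

\ref{glue:b} Each piece contained in $C$ or $C'$ is joined to $B$ by an open edge, so each of these clusters contains at most $k$ pieces.
At least $k^2dn$ edges of $G$ join $C$ to $C'$ and are not incident to $V(B)$.
Hence some pieces $J\subseteq C$ and $J'\subseteq C'$ are joined by at least $dn$ edges, and each of them has at least $n$ vertices adjacent to the other.
Choose open edges $f$ from $J$ to a vertex $y$ of $B$, and $f'$ from $J'$ to a vertex $y'$ of $B$.
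The vertices $x_u,x_v,y,y'$ are distinct, as they lie in four distinct clusters.

By \ref{B:Menger}, there are two disjoint paths in $B$ from $\{x_u,x_v\}$ to $\{y,y'\}$.
The properties of $J$ and $J'$ just obtained are symmetric, so we may assume that the path from $x_v$ ends at $y$.
Open the two paths and the edges $f_u,f_v,f,f'$, and close all other edges incident to $V(B)$.
The new clusters of $u$ and $v$ are as in \ref{glue:a}, with $J'$ attached to the first by the single edge $f'$ and $J$ attached to the second by the single edge $f$.
They are distinct, and $f$ is a bridge of the cluster of $v$ with branch $J$.
\end{proof}

\subsection{The $2$-connected case}

\begin{prop}\label{prop:two}
Let $G$ be a $2$-connected quasi-transitive graph, and let $p\in(0,1)$ satisfy $\inf_{x,y}\varphi_{x,y}(p)=0$.
Then for any adjacent vertices $u,v$, the set $\tau(C_v,C_u)$ is finite $\pr_p$-almost surely.
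\end{prop}

\begin{proof}
Fix $\eta\in(0,1)$.
We will find $M$ such that
\begin{equation}\label{eq:goal}
\psi_M(q)\le2\eta\qquad\text{for every }q\in[p/2,p]\text{ with }\chi(q)<\infty.
\end{equation}
Let us first see why this suffices.
By Lemma~\ref{lem:ae}, there is a sequence of such $q$ increasing to $p$.
Suppose that $|\tau(C_v,C_u)|\ge M$ in $\omega_p$.
This is witnessed by the event $u\nconn v$, which persists in $\omega_q$ for $q<p$, and by finitely many open edges, whose labels are almost surely less than $p$.
So the same inequality holds in $\omega_q$ for all $q<p$ close enough to $p$.
Fatou's lemma then gives $\psi_M(p)\le2\eta$, and $\eta$ is arbitrary.

\medskip
\noindent\textbf{Choice of constants.}
Let $W$ be given by Proposition~\ref{prop:room}, and let $O$ be a set of representatives of the orbits of $\Aut(G)$.
By \ref{B:finite}, there is a finite $2$-connected subgraph $B$ that contains $W$, $O$, and all neighbors of $O$.
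For each $z\in V$ choose $\gamma_z\in\Aut(G)$ with $z\in\gamma_zO$.
Then $\gamma_zB$ contains $\gamma_zW$, $z$, and all neighbors of $z$.

Let $k$ be the number of edges incident to $V(B)$, let $R:=|V(B)|$, and let $\Delta$ be the largest number of vertices in a ball of radius $R$ in $G$.
Put
\[
\lambda:=\min(p/2,1-p)^k,\qquad\eps:=\frac{\eta\lambda^2(p/2)^R}{4\Delta^2}.
\]
Let $n$ be given by Proposition~\ref{prop:bridges} for $d$, $p$, and $\eps$, and put $M:=k+k^2dn$.
None of these choices depends on $q$.

On the event $u\nconn v$, let $A$ be the set of vertices outside $K$ within distance $R$ of $K$.
Let $\Lambda_n$ be the number of $n$-large bridges of $C_v$ when $A$ is the marked set.
On the event $u\conn v$, put $A:=\emptyset$ and $\Lambda_n:=0$.
Suppose, towards a contradiction, that some $q\in[p/2,p]$ has $\chi(q)<\infty$ and $\psi_M(q)>2\eta$.
Note that $\chi(q)>0$, since $u$ and $v$ are adjacent.

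\medskip
\noindent\textbf{Lower bound on $\E_q\Lambda_n$.}
If $z\in\tau(C_v,C_u)$, then $C_u$ and $C_v$ are distinct and both meet $\gamma_zB$.
By Lemma~\ref{lem:glue}\ref{glue:a} and \eqref{eq:energy},
\[
\pr_q\big(\cN(\gamma_zW)\big)\ge\lambda\,\pr_q\big(z\in\tau(C_v,C_u)\big).
\]
Proposition~\ref{prop:room} gives
\[
\pr_q\big(\cD_M(\gamma_zW)\big)\ge\frac\eta2\,\pr_q\big(\cN(\gamma_zW)\big).
\]
On $\cD_M(\gamma_zW)$ we can apply Lemma~\ref{lem:glue}\ref{glue:b} to $\gamma_zB$.
The head of the resulting bridge is within distance $R$ of every vertex of $\gamma_zB$, and hence of both $z$ and the new cluster of $u$.
In particular this bridge is $n$-large.
By \eqref{eq:energy} again,
\[
\pr_q(\text{some $n$-large bridge has its head within distance $R$ of $z$})\ge\lambda\,\pr_q\big(\cD_M(\gamma_zW)\big).
\]
Combine the last three inequalities and sum over $z\in V$.
Each bridge is counted for at most $\Delta$ values of $z$, so
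\begin{equation}\label{eq:lower}
\Delta\,\E_q\Lambda_n\ge\frac{\eta\lambda^2}{2}\,\chi(q).
\end{equation}

\medskip
\noindent\textbf{Upper bound on $\E_q\Lambda_n$.}
Condition on $K$, and suppose that $v\notin K$.
Then $A$ is determined, and $C_v$ is the cluster of $v$ in Bernoulli$(q)$ percolation on $G\setminus K$.
Applying Proposition~\ref{prop:bridges} to this graph and averaging over $K$, we obtain $\E_q\Lambda_n\le\eps\,\E_q|L\cap A|$.

For $w\in A$, choose a shortest path in $G$ from $w$ to $K$, and let $w^*$ be its last vertex outside $K$.
The part from $w$ to $w^*$ avoids $K$ and has fewer than $R$ edges.
So the Harris inequality gives $\pr_q^K(v\conn w^*)\ge q^R\,\pr_q^K(v\conn w)$.
Each $w^*$ is adjacent to $K$ and arises from at most $\Delta$ vertices $w$.
Summing over $w$ and averaging over $K$ gives $\E_q|L\cap A|\le\Delta q^{-R}\chi(q)$.
Therefore
\begin{equation}\label{eq:upper}
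\Delta\,\E_q\Lambda_n\le\eps\Delta^2(p/2)^{-R}\chi(q)=\frac{\eta\lambda^2}{4}\,\chi(q).
\end{equation}
Since $0<\chi(q)<\infty$, the bounds \eqref{eq:lower} and \eqref{eq:upper} are incompatible.
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $G$ is infinite and $p\in(0,1)$.
Suppose that with positive probability two distinct clusters $C,C'$ have an infinite touching set.
Any two edges between $C$ and $C'$ lie on a common cycle, completed by an open path in $C$ and an open path in $C'$.
So all these edges and paths lie in one block $H$ of $G$, and the restriction of $\omega$ to $H$ also has two distinct clusters with an infinite touching set.

There are countably many blocks and edges.
Hence we can fix a block $H$ and an edge $\{u,v\}$ of $H$ such that, in Bernoulli$(p)$ percolation on $H$, the set $\tau(C_v,C_u)$ is infinite with positive probability.
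The graph $H$ is infinite and $2$-connected, and it is quasi-transitive by \ref{B:qt}.
It has at least two infinite clusters with positive probability, and hence almost surely, by ergodicity.
By Theorem~\ref{thm:decay}, $H$ satisfies the hypothesis of Proposition~\ref{prop:two}, which gives a contradiction.
This proves cluster repulsion.

For the second assertion, fix any $u,v\in V$ and condition on $K$, with $v\notin K$.
Let $A_i$ be the set of vertices at distance exactly $i$ from $K$.
We have shown that $L\cap A_1$ is almost surely finite.
Let $i\ge2$, and for each $w\in A_i$ fix an edge $e_w$ from $w$ to $A_{i-1}$.
These edges are distinct and are not incident to $K$.
Explore $L$ from $v$ under $\pr_p^K$.
If $L\cap A_i$ is infinite, then infinitely many of the $e_w$ are revealed.
Each is open with conditional probability $p$ when it is revealed, so almost surely infinitely many of them are open, and then $L\cap A_{i-1}$ is infinite.
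By induction, every $L\cap A_i$ is almost surely finite.
A union over the countably many pairs $u,v$ completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Touching sets of infinite expected size}\label{sec:example}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use a tree-like Cayley graph, on which connection probabilities satisfy a finite recursion; see \cite{Spa09} for a general study of such graphs.
At a suitable parameter, the touching set contains a critical branching process.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $b:=3000$, and let $G$ be the Cayley graph of
\[
\big\langle s,t_0,\dots,t_b\ \big|\ s^2=t_i^2=(st_i)^3=1\text{ for }0\le i\le b\big\rangle
\]
with respect to the given generators.
This graph is a union of hexagons whose edges are labeled alternately by $s$ and by some $t_i$; we call these \textit{$s$-edges} and \textit{$t$-edges}.
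The $s$-edges form a perfect matching, each of them lies in $b+1$ hexagons, and the incidence graph of $s$-edges and hexagons is a tree.

Root this tree at a hexagon $h_0$, and let $e_0=\{u,v\}$ be an $s$-edge of $h_0$.
Every $s$-edge $e$ has $b$ hexagons directly below it.
Each of them contains three $t$-edges and two further $s$-edges, which we call \textit{children} of $e$ and \textit{siblings} of each other.
Let $G_e$ be the union of $e$ and all hexagons descending from it, and call $e$ \textit{linked} if its endpoints are joined by an open path in $G_e$.
Then $e$ is linked exactly when it is open, or some hexagon directly below it has three open $t$-edges and two linked children.
Since open paths are finite, the probability $y$ that $e$ is linked is the limit of the iterates at $0$, and hence the least fixed point in $[0,1]$, of
\[
F_p(x):=1-(1-p)(1-p^3x^2)^b.
\]

\medskip
\noindent\textbf{Choice of $p$.}
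The minimum of $F_p(x)-x$ over $x\in[0,1/2]$ is continuous in $p$, negative at $p=0$, and positive at $p=1$.
Fix $p\in(0,1)$ for which it is zero, so that $0<y\le1/2$.
Suppose that $y=1/2$.
Then $(1-p^3/4)^b\ge1/2$, and hence $(1-p^3/16)^b\ge(1-p^3/4)^{b/4}\ge2^{-1/4}$.
Together with $F_p(1/4)\ge1/4$, this gives $1-p\le\frac34\cdot2^{1/4}<\frac9{10}$.
But then $(1-p^3/4)^b\le e^{-3/4}<1/2$, a contradiction.
So $y$ is an interior minimum of $F_p(x)-x$, and $F_p'(y)=1$.

\medskip
\noindent\textbf{The branching process.}
Suppose that $e$ is not linked.
Call a child of $e$ \textit{decisive} if the three $t$-edges of its hexagon are open and its sibling is linked.
A decisive child is not linked, and if it became linked then so would $e$.
Given that $e$ is not linked, its $b$ hexagons are independent, and each contains a decisive child, necessarily unique, with probability
\[
\pi:=\frac{2p^3y(1-y)}{1-p^3y^2}.
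\]
Given which children $f$ are decisive, the configurations in the corresponding $G_f$ are independent, and each is conditioned only on $f$ not being linked.
So, given that $e_0$ is not linked, $e_0$ and its iterated decisive children form a Galton--Watson tree with Binomial$(b,\pi)$ offspring.
Using $1-y=(1-p)(1-p^3y^2)^b$, we find that the mean is $b\pi=F_p'(y)=1$.
The tree therefore has at least $n$ members with probability at least $c_0n^{-1/2}$, for some $c_0>0$ \cite{Ott49}.
Each member is a closed edge whose opening would link $e_0$, so it joins the cluster of $u$ in $G_{e_0}$ to that of $v$.
Distinct members have no common endpoint.

\medskip
\noindent\textbf{Making the clusters infinite.}
Since $2y(1-y)\le1-y^2$, we have $1/b=\pi\le p^3$, and so $pb>1$.
Each endpoint of an $s$-edge $e$ is the root of a $b$-ary tree of $t$-edges in $G_e$, so it lies in an infinite cluster of $G_e$ with positive probability.
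List the vertices of $h_0$ in cyclic order as $u,v,v',v'',u'',u'$.
Consider the event that $\{u,u'\}$ and $\{v,v'\}$ are open, $\{u'',v''\}$ is closed, and $u'$ and $v'$ lie in infinite clusters of $G_{\{u',u''\}}$ and $G_{\{v',v''\}}$, respectively.
It has positive probability and is independent of the configuration in $G_{e_0}$.
If it occurs and $e_0$ is not linked, then $C_u$ and $C_v$ are distinct and infinite, and $|\tau(C_v,C_u)|$ is at least the size of the Galton--Watson tree.
This proves the proposition.
\end{proof}

\end{document}
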